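\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\C{\mathbb{C}}\def\N{\mathbb{N}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}
\def\A{\mathbf{A}}\def\tA{\widetilde{\mathbf{A}}}\def\tD{\tilde{D}}
\def\B{\mathbf{B}}\def\F{\mathbf{F}}\def\J{\mathbf{J}}\def\M{\mathbf{M}}
\def\Sh{\mathbf{Sh}}\def\SH{\mathbf{SH}}\def\HH{\mathsf{H}}
\def\Y{\mathcal{Y}}\def\OO{\mathcal{O}}\def\bj{\mathbf{j}}
\def\p{\mathfrak{p}}\def\n{\mathfrak{n}}\def\SG{\mathfrak{S}}
\def\hi{\hat\imath}\def\hj{\hat\jmath}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theoab}{Theorem}
\numberwithin{equation}{section}

\title{A presentation of the nilpotent cohomological Hall algebra of a quiver}
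\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all the relations in the nilpotent cohomological Hall algebra of an arbitrary quiver without loops, over the polynomial ring of equivariant parameters. They are divided difference analogues of the Serre relations. For quivers with loops the same presentation holds after an explicit localization. Over the field of parameters, quadratic and cubic relations suffice. This presents one half of the Maulik--Okounkov Yangian of any quiver, and the one-loop case is the theorem of Arbesfeld and Schiffmann.
\end{abstract}

\maketitle

\centerline{\small{INTRODUCTION}}

\vspace{.1in}

Arbesfeld and Schiffmann \cite{AS} showed that the positive part $\SH^>$ of the deformed $W_{1+\infty}$ algebra is defined, over $\C(\kappa)$, by quadratic and cubic relations. This algebra is the cohomological Hall algebra of the one-loop quiver. Every quiver $Q$ has such a Hall algebra \cite{SV2,YZ}, which is one half of its Maulik--Okounkov Yangian \cite{MO,BD,SV3}, and one would like to know the relations in general. Over the ring $R$ of equivariant parameters they are known for the one-loop quiver \cite{D2,MMSV} and for affine quivers \cite{DPSSV}. For general $Q$ the closest result is due to Negu\c{t}, Sala and Schiffmann \cite{NSS}: over the field of parameters, the \emph{K-theoretic} Hall algebra is defined by quadratic and cubic relations (see also \cite{Ne}). In cohomology, generators over that field are known \cite{JN,MW}. The analogue of \cite{NSS} is stated as an expectation in \cite{DPSSV}, where a Yangian is defined by quadratic, cubic and Serre relations. To our knowledge no presentation over $R$ was known for a wild quiver.

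\vspace{.1in}

Let $\A$ be the Hall algebra of the nilpotent stack of $Q$, and let $m_{ij}$ be the number of arrows from $i$ to $j$ in the doubled quiver. We write down a family of relations $S^n_{ij}$ for each $1\leqslant n\leqslant m_{ij}+1$. If $Q$ has no loops, they define $\A$ over $R$, hence at every value of the parameters (Theorem~\ref{T:1}). Every value of $n$ is needed, so quadratic, cubic and Serre relations are \emph{not} enough over $R$ once some $m_{ij}\geqslant 3$. Setting the parameters to zero gives an explicitly presented Lie algebra whose graded root multiplicities determine the whole Kac polynomials. If $Q$ has loops, the same relations define $\A$ after inverting certain loop weights, and over the field of parameters the quadratic and cubic ones suffice (Theorem~\ref{T:2}). This confirms the expectation of \cite{DPSSV}, with a different form of the cubic relations.

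\vspace{.1in}

The proof is geometric. We invert the map from the presented algebra to $\A$ on the locus of modules containing a given simple module, and glue these inverses by comparing them with the ones obtained from simple quotients. Several ingredients are borrowed. The stratification by the socle goes back to \cite{L,KS} and is used in \cite{SV2} to find generators. The Euler class argument is that of Atiyah and Bott \cite{AB}. The varieties of 4.5 are unstable versions of tensor product varieties of type $A_1$ \cite{Na}, and the leading terms of our relations are modelled on the relations of Weyl modules \cite{CP}. The removal of loops by localization is in the spirit of \cite{GTL,BT}.

\vspace{.1in}

Section 1 defines $\A$, and Section 2 collects the results that we quote. The theorems are stated in Section 3 and proved in Sections 4 and 5.

\section{Definition of $\A$}

\paragraph{\textbf{1.1. Quivers and parameters.}} Let $Q=(I,E)$ be a finite quiver, with loops and multiple arrows allowed. Let $\bar E=E\sqcup E^*$ be the set of arrows of its double, and $m_{ij}$ the number of arrows $i\to j$ in $\bar E$. Put $T=(\C^*)^E\times\C^*$ and
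$$R=H^*_T=\Q[\hbar,u_e\,;\,e\in E],\qquad u_{e^*}=\hbar-u_e .$$
Let $K$ be the fraction field of $R$ and $R^+$ its augmentation ideal. With products taken over $E$, set
$$p_{ij}(t)=\prod_{e:j\to i}(t+u_e)\prod_{e:i\to j}(u_e-\hbar-t),\qquad \zeta_{ij}(t)=(1-\hbar/t)^{\delta_{ij}}\,p_{ij}(t).$$
Then $p_{ij}$ has degree $m_{ij}$, and $p_{ji}(-t)=p_{ij}(t-\hbar)$. We write $\delta_i$ for the basis vectors of $\N^I$, and $\langle v,v'\rangle=\sum_iv_iv'_i-\sum_{e:i\to j}v_iv'_j$.

\vspace{.1in}

\paragraph{\textbf{1.2. The Hall algebra.}} Let $V=\bigoplus_iV_i$ have dimension $v\in\N^I$. Put $G_v=\prod_iGL(V_i)$ and $\Rep_v=\bigoplus_{e:i\to j}\Hom(V_i,V_j)$, the sum being over $\bar E$. The torus $T$ scales the summand $e$ with weight $u_e$. Let $\Lambda_v\subset\Rep_v$ be the set of nilpotent representations on which $\mu=\sum_{e\in E}[x_e,x_{e^*}]$ vanishes. We call its points \emph{modules}, and write $S_i$ for the module of dimension $\delta_i$. Using Borel--Moore homology with rational coefficients, set
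$$\A=\bigoplus_v\A_v,\qquad \A_v=H_*^{G_v\times T}(\Lambda_v).$$

Fix $V''\subset V$ of dimension $v''$, with quotient of dimension $v'$. Let $P$ be its stabilizer and $\n$ the nilradical of $\mathrm{Lie}\,P$. The representations which preserve $V''$ and induce a point of $\Lambda_{v'}\times\Lambda_{v''}$ form a vector bundle $X$ over $\Lambda_{v'}\times\Lambda_{v''}$, and $\mu$ maps $X$ to $\n$. The product $\A_{v'}\otimes\A_{v''}\to\A_v$ is $(-1)^{\langle v',v''\rangle}$ times the composite of the pullback to $X$, the refined Gysin map along $\{0\}\subset\n$, and the pushforward along $G_v\times_P(X\cap\Lambda_v)\to\Lambda_v$. Thus submodules are written on the right. The product is associative, and longer products are computed in the same way from longer flags \cite{SV2,YZ}. The same recipe defines products with supports in closed invariant subsets. We set $D_{i,k}=c_1(V_i)^k\cap[\Lambda_{\delta_i}]$.

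\section{Link to shuffle algebras, Yangians and $W_{1+\infty}$}

\paragraph{\textbf{2.1. Shuffle algebras.}} Let $z_{i,a}$ be the Chern roots of $V_i$; we say that $z_{i,a}$ has colour $i$. Put $\Sh_v=H^*_{G_v\times T}=R[z_{i,a}]^{\SG_v}$. The sum $\Sh=\bigoplus_v\Sh_v$ is an algebra for
$$f*g=\sum_{\text{shuffles}}f(z')\,g(z'')\prod\zeta_{ij}(z'_{i,a}-z''_{j,b}).$$
Pushing forward to $\Rep_v$ gives an algebra map $\iota:\A\to\Sh$. It sends $D_{i,k}$ to $z_{i,1}^k\prod_eu_e$, where $e$ runs over the loops of $\bar E$ at $i$.

We will also need other tori $T$, acting through characters $u_e$ with $u_e+u_{e^*}=\hbar$; then $R=H_T^*$. Call $T$ \emph{large} if it has a cocharacter scaling $E$ with weight one and fixing $E^*$, and another with the roles exchanged. The torus of 1.1 is large. We use the following result of Schiffmann and Vasserot \cite[Thm.~A, Prop.~4.6]{SV2}; see also \cite{D1} and \cite[\S 1.1]{SV3}. In the absence of loops their $\Lambda^1(v)$ is our $\Lambda_v$.

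\begin{theoab} Suppose that $Q$ has no loops and $T$ is large.
\begin{enumerate}
\item[(i)] $\A_v$ is pure, even and free over $R$.
\item[(ii)] $\A_v$ is torsion free over $\Sh_v$; equivalently, $\iota$ is injective.
\item[(iii)] Place $H_{-2\langle v,v\rangle-2d}(\Lambda_v/G_v)$ in degree $d$. Then $\A/R^+\A$ has graded character $\mathrm{Exp}\big(\sum_{v\neq0}a_v(q)y^v/(1-q)\big)$, where $a_v$ is the Kac polynomial.
\end{enumerate}
\end{theoab}

For this grading $D_{i,k}$ has degree $k$, and the parameters have degree one. By (i), the Hall algebra of any subtorus is a specialization of $\A$.

\vspace{.1in}

\paragraph{\textbf{2.2. Yangians.}} By the localization theorem, $\A\otimes K$ is also the localized Hall algebra of the stack of all preprojective representations. Up to the conventions for signs and for the order of the factors, it is therefore one half of the Maulik--Okounkov Yangian over $K$ \cite{BD,SV3}. This is not used in the proofs.

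\vspace{.1in}

\paragraph{\textbf{2.3. The one-loop quiver.}} Here $\zeta(t)=-h(t)/t$, with $h(t)=(t-\hbar)(t+u)(t+\hbar-u)$. By homogeneity we may set $\hbar=1$ and $u=\kappa$. The subalgebra of $\Sh\otimes\C(\kappa)$ generated in dimension one is then $\SH^>$, by \cite[Cor.~6.4]{SV1}. The sign of $\zeta$ is removed by rescaling dimension $n$ by $(-1)^{n(n-1)/2}$.

\section{Presentation of $\A$}

\paragraph{\textbf{3.1. Generators and relations.}} Let $\F$ be the free $R$-algebra on symbols $\tD_{i,k}$, with $i\in I$ and $k\geqslant0$. For a word $i_1\dots i_N$ and $g\in R[t_1,\dots,t_N]$, let $\langle g\rangle_{i_1\dots i_N}$ be the image of $g$ under the $R$-linear map $t_1^{k_1}\cdots t_N^{k_N}\mapsto\tD_{i_1,k_1}\cdots\tD_{i_N,k_N}$. The divided difference of a polynomial $p$ is the symmetric polynomial
$$p[y_1,\dots,y_n]=\sum_a\frac{p(y_a)}{\prod_{b\neq a}(y_a-y_b)}.$$
For $p=t^m$ it is the complete symmetric polynomial $h_{m-n+1}(y)$.

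Let $i,j\in I$, possibly equal, and let $0\leqslant k\leqslant n$. Set
\begin{align*}
c_k&=p_{ij}[z_1-w-\hbar,\dots,z_k-w-\hbar,\ z_{k+1}-w,\dots,z_n-w],\\
d_k&=\prod_{a<b}p_{ii}(z_b-z_a)\cdot\Big(\prod_{a\leqslant k}(z_a-w+\hbar)\prod_{a>k}(z_a-w-\hbar)\Big)^{\delta_{ij}} .
\end{align*}
For $f\in R[z_1,\dots,z_n]^{\SG_n}[w]$ define
\begin{equation}\label{E:S}
S^n_{ij}(f)=\sum_{k=0}^n(-1)^k\binom nk\,\langle f\,c_k\,d_k\rangle_{i^k\,j\,i^{n-k}},
\end{equation}
where the variables of the $k$th term are read in the order $z_1,\dots,z_k,w,z_{k+1},\dots,z_n$. Let $\tA$ be the quotient of $\F$ by the relations
$$S^n_{ij}(f)=0\qquad\text{for all } i,j\in I,\quad 1\leqslant n\leqslant m_{ij}+1,\quad\text{and all }f.$$
For $n=1$ these are the usual quadratic relations. In particular the elements $S^1_{ii}(f)$ are the
\begin{equation}\label{E:Sii}
\langle g\cdot(t_2-t_1-\hbar)\,p_{ii}(t_2-t_1)\rangle_{ii},\qquad g\text{ symmetric}.
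\end{equation}
If $i\neq j$ and there is no loop at $i$, then $d_k=1$. If moreover $n=m_{ij}+1$, then $c_k$ is a constant sign and (\ref{E:S}) is the Serre relation.

\vspace{.1in}

\paragraph{\textbf{3.2. Quivers without loops.}}

\begin{theo}\label{T:1} If $Q$ has no loops, there is an isomorphism of $R$-algebras
$$\phi:\tA\stackrel{\sim}{\longrightarrow}\A,\qquad \tD_{i,k}\mapsto D_{i,k}.$$
\end{theo}

\begin{cor} Let $Q$ have no loops, let $i\neq j$ and $1\leqslant n\leqslant m_{ij}+1$. Any set of homogeneous defining relations between the $D_{i,k}$ over $R$ contains one of dimension $n\delta_i+\delta_j$.
\end{cor}
\begin{proof} We show that $S^n_{ij}(1)$ is not in the ideal generated by the relations of smaller dimension. Work modulo $R^+$ and put $m=m_{ij}$. The element $S^n_{ij}(1)$ has degree $m-n+1$, whereas the smaller relations involving both $i$ and $j$ have larger degree. Now take the component on the word $i^nj$ and symmetrize it in $z$. This kills all multiples of (\ref{E:Sii}), and sends $S^n_{ij}(1)$ to a nonzero multiple of $h_{m-n+1}(z_1-w,\dots,z_n-w)$.
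\end{proof}

Let $\mathfrak L$ be the Lie algebra over $\Q$ generated by the $D_{i,k}$, subject to $[D_{i,k},D_{i,l}]=0$ and
$$\sum g_{k_1,\dots,k_n,l}\,\ad(D_{i,k_1})\cdots\ad(D_{i,k_n})(D_{j,l})=0 .$$
Here $i\neq j$, $1\leqslant n\leqslant m_{ij}+1$, and $\sum g_{k_1,\dots,k_n,l}\,z_1^{k_1}\cdots z_n^{k_n}w^l$ is any multiple of $h_{m_{ij}-n+1}(z_1-w,\dots,z_n-w)$ which is symmetric in $z$.

\begin{cor} If $Q$ has no loops, the non-equivariant Hall algebra $\A/R^+\A$ is $U(\mathfrak L)$, and
$$a_v(q)=(1-q)\sum_{d\geqslant0}\dim(\mathfrak L_{v,d})\,q^d .$$
\end{cor}
\begin{proof} Modulo $R^+$, the relations of $\tA$ become those of $\mathfrak L$. Now compare the PBW theorem with 2.1(iii).
\end{proof}

The degree zero part of $\mathfrak L$ is the positive part of the Kac--Moody algebra, so at $q=0$ this formula is Hausel's theorem \cite{H}.

\vspace{.1in}

\paragraph{\textbf{3.3. Arbitrary quivers.}} Let $R_0$ be obtained from $R$ by inverting $u_e+k\hbar$ for all loops $e$ and all $k\in\Z$. A similar condition on loops appears in \cite{JN}. Let $R_1\subset K$ be obtained by further inverting $u_e-u_{e'}+k\hbar$ for all $k\in\Z$ and all distinct $e,e'\in\bar E$ with the same source and the same target.

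\begin{theo}\label{T:2} Let $Q$ be any quiver.
\begin{enumerate}
\item[(a)] There is an isomorphism $\tA\otimes R_0\simeq\A\otimes R_0$ sending $\tD_{i,k}$ to $D_{i,k}$. The map $\iota$ identifies this algebra with the subalgebra of $\Sh\otimes R_0$ generated by the $z_{i,1}^k$.
\item[(b)] Over $R_1$, and in particular over $K$, the quadratic and cubic relations $S^1_{ij}(f)=S^2_{ij}(f)=0$ imply all the others.
\end{enumerate}
\end{theo}

In 5.5 we deduce the theorem of \cite{AS} in its original form. Some localization is unavoidable when there are loops. If $i$ carries $g\geqslant 1$ loops, then $\Lambda_{2\delta_i}$ has dimension $2g+1$, while the products $D_{i,k}D_{i,l}$ are cycles of dimension at most $2g$. So the $D_{i,k}$ do not generate $\A$ over $R$. We do not obtain a presentation over $R$ in that case, and we do not claim that $R_0$ is the smallest possible localization.

\section{Proof of Theorem~\ref{T:1}}

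\paragraph{\textbf{4.1.}} For the moment $Q$ is arbitrary. Let $\pi:\F\to\Sh$ be the algebra map sending $\tD_{i,k}$ to $z^k_{i,1}$. Thus $\pi\langle g\rangle_{i_1\dots i_N}$ is the symmetrization of $g\prod_{a<b}\zeta_{i_ai_b}(t_a-t_b)$. We check that $\pi(S^n_{ij}(f))=0$.

Put $y_a=z_a-w$ and $p=p_{ij}$. In the $k$th term of (\ref{E:S}), the product of $d_k$ with all the factors $\zeta$ is
\begin{equation}\label{E:Delta}
\Delta\cdot\prod_{a<b}\Big(1-\frac{\hbar}{y_a-y_b}\Big)\prod_{a\leqslant k}p(y_a)\prod_{b>k}p(y_b-\hbar),
\end{equation}
where $\Delta=\prod_{a\neq b}p_{ii}(z_a-z_b)\prod_a\big((y_a^2-\hbar^2)/y_a\big)^{\delta_{ij}}$ is symmetric in $z$ and independent of $k$. The sum over $\SG_k$ of $\prod_{a<b\leqslant k}(1-\hbar/(y_a-y_b))$ is a polynomial of degree at most zero in $y$, and equals $k!$. Hence symmetrizing in $z$ gives $n!f\Delta\sum_X(-1)^{|X|}c_X\omega_X$. Here $X$ runs over the subsets of $\{1,\dots,n\}$, $c_X$ is the divided difference of $p$ at the nodes $y_a-\hbar$ for $a\in X$ and $y_b$ for $b\notin X$, and
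$$\omega_X=\prod_{a\in X}p(y_a)\prod_{b\notin X}p(y_b-\hbar)\prod_{a\in X,\,b\notin X}\frac{y_a-y_b-\hbar}{y_a-y_b}.$$
Expand each $c_X$ as a sum over its nodes. For $s\notin X$, the $s$th node contributes the same amount to $c_X\omega_X$ and to $c_{X\cup s}\,\omega_{X\cup s}$, namely
$$p(y_s)\,p(y_s-\hbar)\prod_{a\neq s}(y_s-y_a)^{-1}$$
times the factors of $\omega_X$ which do not involve $y_s$. So the alternating sum vanishes.

\emph{For the rest of this section, $Q$ has no loops and $T$ is any large torus.} Since $\iota$ is injective, $\phi$ is well defined.

\vspace{.1in}

\paragraph{\textbf{4.2.}} Put $\A_i=\bigoplus_n\A_{n\delta_i}=\bigoplus_nR[z_1,\dots,z_n]^{\SG_n}$, and let $\A_i^+$ be the sum over $n>0$. Modulo $R^+$, the relations (\ref{E:Sii}) say that the $\tD_{i,k}$ commute, and $\A_i$ becomes the polynomial algebra on the $D_{i,k}$. As $\A_i$ is free over $R$, the graded Nakayama lemma shows that $\phi$ is bijective in the dimensions $n\delta_i$. We regard $\A_i$ as a subalgebra of $\tA$ as well.

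\vspace{.1in}

\paragraph{\textbf{4.3.}} For a variety $X$ with a group action, let $\HH(X)=\bigoplus_kW_{-k}H_k(X)$ be the lowest weight part of its equivariant Borel--Moore homology. The group, which always includes $T$, will be clear from the context. Proper pushforwards, smooth and refined pullbacks and Chern classes preserve $\HH$. By purity, $\HH(\Lambda_v)=\A_v$.

The functor $W_{-k}$ is exact and kills $H_{k-1}$. So for $Y\subset X$ closed, and for a finite closed cover $X=\bigcup X_a$, we have exact sequences
\begin{gather}
\HH(Y)\to\HH(X)\to\HH(X\setminus Y)\to0,\label{E:loc}\\
\bigoplus_{a\neq b}\HH(X_a\cap X_b)\to\bigoplus_a\HH(X_a)\to\HH(X)\to0,\label{E:MV}
\end{gather}
just as for Chow groups. The second follows from Mayer--Vietoris by induction on the number of sets.

\vspace{.1in}

\paragraph{\textbf{4.4.}} Fix $i\in I$. Put $U=V_i$ and $W=\bigoplus_{e:i\to j}V_j$, the sum being over $\bar E$. A representation is a triple $(\alpha,\beta,x')$. Here $\beta:U\to W$ collects the arrows leaving $i$, the map $\alpha:W\to U$ collects those entering $i$, and $x'$ collects the others. We choose the signs in $\alpha$ so that $\mu_i=\alpha\beta$. Let
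$$Z_i=\{\ker\beta\neq0\},\qquad Z_i^*=\{\coker\alpha\neq0\}$$
be the closed sets of modules having $S_i$ as a submodule, respectively as a quotient. By nilpotency, each of the families $(Z_i)_{i\in I}$ and $(Z_i^*)_{i\in I}$ covers $\Lambda_v$ for $v\neq0$.

Let $C=(C_v)$ be a family of closed invariant subsets of the $\Lambda_v$. Call it \emph{right saturated} if $M\in C\Leftrightarrow M/M''\in C$ whenever the submodule $M''$ is a sum of copies of $S_i$. Then $\HH(C)=\bigoplus_v\HH(C_v)$ is a right $\A_i$-module, and we put $\HH(C)^r=\sum_{s\geqslant r}\HH(C)\,\A_{s\delta_i}$. Define $C^{\geqslant r}$, $C^{=r}$ and $C^{\leqslant r}$ by the corresponding condition on $\dim\ker\beta$.

\begin{lem}\label{L:1} Let $C$ be right saturated. Then $\HH(C)^r$ is the image of $\HH(C^{\geqslant r})$ in $\HH(C)$, and multiplication induces an isomorphism
$$\big(\HH(C)/\HH(C)^1\big)\otimes_R\A_{r\delta_i}\stackrel{\sim}{\longrightarrow}\HH(C)^r/\HH(C)^{r+1}.$$
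\end{lem}
\begin{proof} Fix $U''\subset U$ of dimension $r$. Consider the modules in $C_v$ with $\ker\beta=U''$. Such a module consists of a quotient $(\alpha',\beta',x')$ in $C^{=0}_{v-r\delta_i}$ and a map $\alpha'':W\to U''$ with $\alpha''\beta'=0$. So these modules form the vector bundle $\Hom(\coker\beta',U'')$ over $C^{=0}_{v-r\delta_i}$, and pullback gives
\begin{equation}\label{E:stratum}
\HH(C_v^{=r})\simeq\HH(C^{=0}_{v-r\delta_i})\otimes_\Q\Q[z_1,\dots,z_r]^{\SG_r}.
\end{equation}
For $f\in\A_{r\delta_i}$, a product $\gamma f$ is defined with support in $C^{\geqslant r}$. When $\beta'$ is injective, the section $\alpha''\mapsto\alpha''\beta'$ of $\n$ is a surjective linear map, so the refined pullback is an ordinary one. Therefore $\gamma f$ restricts on $C^{=r}$ to $\pm\gamma|_{C^{=0}}\otimes f$. The first claim follows from (\ref{E:loc}) by descending induction on $r$. In particular $\HH(C)/\HH(C)^1=\HH(C^{=0})$.

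The map in the second claim is clearly surjective. Its composite with the restriction to $C^{\leqslant r}$ is, up to sign, the pushforward $\HH(C^{=r})\to\HH(C^{\leqslant r})$. This inclusion is the base change of a regular embedding, given by the same rank conditions in $\Hom(U,W)$. So pushforward followed by refined pullback is multiplication by the Euler class of $\Hom(\ker\beta,\coker\beta)$. In terms of (\ref{E:stratum}) this class is $\pm(z_1\cdots z_r)^{\dim\coker\beta}$ plus terms of lower degree in $z$. Multiplication by it is injective.
\end{proof}

Exchanging submodules with quotients, and $\ker\beta$ with $\coker\alpha$, gives the same lemma for left saturated families and left multiplication. Taking $C=\Lambda$, we see that the images of $\HH(Z_i)$ and $\HH(Z_i^*)$ in $\A$ are $\A\A_i^+$ and $\A_i^+\A$. Since the $Z_i$ cover $\Lambda_v$, induction on $v$ shows that \emph{$\phi$ is surjective}.

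\vspace{.1in}

\paragraph{\textbf{4.5.}} Keep $i$ fixed and let $\bj=(j_1,\dots,j_\ell)$ be a nonempty word in $I\setminus\{i\}$. Let $Q^\star$ be the star-shaped quiver with centre $i$ and leaves $1,\dots,\ell$, in which the leaf $t$ is joined to $i$ exactly as $j_t$ is in $Q$. Put dimension one at each leaf and $n$ at the centre. Then $W=W_1\oplus\dots\oplus W_\ell$ with $\dim W_t=m_{ij_t}$. Set $W^t=W_t\oplus\dots\oplus W_\ell$ and $W^{\ell+1}=0$, and let
$$\Y_{\bj,n}=\{(\alpha,\beta)\;;\;\alpha\beta=0,\ \ \beta\alpha(W^t)\subset W^{t+1}\text{ for all }t\}.$$
This is the set of $Q^\star$-modules with a composition series in which the leaves occur in the order $1,\dots,\ell$ from top to bottom. The family $\Y_\bj=(\Y_{\bj,n})_n$ is left and right saturated. For $\ell=1$ we have $\Y_{j,n}=\Lambda_{n\delta_i+\delta_j}$.

Put $\B_j=\bigoplus_n\tA_{n\delta_i+\delta_j}$ and $\B_\bj=\B_{j_1}\otimes_{\A_i}\dots\otimes_{\A_i}\B_{j_\ell}$. Applying $\phi$ to each factor and multiplying for $Q^\star$, with supports, gives a map of $\A_i$-bimodules
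$$\phi_\bj:\B_\bj\to\HH(\Y_\bj).$$
It is linear over $R^\star=R[w_1,\dots,w_\ell]$. Here $w_t$ raises the second index of $\tD_{j_t,k}$ in the $t$th factor, and acts on homology as the Chern class of the leaf $t$.

\begin{lem}\label{L:2} The map $\phi_\bj$ is an isomorphism.
\end{lem}
\begin{proof} Consider the elements
\begin{equation}\label{E:basis}
g_1\tD_{j_1,0}\otimes g_2\tD_{j_2,0}\otimes\dots\otimes g_\ell\tD_{j_\ell,0}\,g_0 ,
\end{equation}
where each $g_t\in\A_{n_t\delta_i}$ is a Schur polynomial $s_\lambda$ in $n_t$ variables, and for $t\geqslant1$ we require $n_t\leqslant m_{ij_t}$ and $\lambda_1\leqslant m_{ij_t}-n_t$. We show that they span $\B_\bj$ over $R^\star$, and that their images form a basis of $\HH(\Y_\bj)$.

For the first point, the graded Nakayama lemma lets us set all the variables of $R^\star$ to zero. Then $\A_i$ is commutative. Write $m=m_{ij_t}$. The term $k=n$ of $S^n_{ij_t}(f)$ is a nonzero scalar times $(fh_{m-n+1})\tD_{j_t,0}$. Let $\mathcal I$ be the ideal of the algebra $\A_i$ generated by the polynomials $fh_{m-n+1}\in\A_{n\delta_i}$, for $1\leqslant n\leqslant m+1$. Then $\mathcal I\tD_{j_t,0}$ vanishes modulo terms with fewer letters $i$ to the left of $\tD_{j_t,0}$.

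Each component $\mathcal I_n$ is an ideal in the ring of symmetric polynomials. We claim that it contains $h_s$ for all $s>m-n$. For $n>m$ it contains everything, since $1\in\mathcal I_{m+1}$. For $1\leqslant n\leqslant m$ it contains $h_{m-n+1}$. If $s>m-n+1$, then by induction on $n$ it also contains the shuffle product of $1\in\A_{\delta_i}$ with $h_s\in\mathcal I_{n-1}$, which is
$$\sum_ah_s(z_1,\dots,\widehat{z_a},\dots,z_n)=nh_s-h_1h_{s-1}.$$
The claim follows by induction on $s$. The quotient by these $h_s$ is the cohomology of the Grassmannian $Gr(n,m)$, and has the allowed Schur polynomials as a basis. Reducing $g_1$, then $g_2$, and so on, we see that the elements (\ref{E:basis}) span.

For the second point, put $U^t=\beta^{-1}(W^t)$. Stratify $\Y_{\bj,n}$ by the numbers $n_t=\dim U^t/U^{t+1}$ and $n_0=\dim U^{\ell+1}$. Fix the flag $U^\bullet$, with nilradical $\n\subset\End(U)$. Then $\beta$ is a filtered map inducing injections $U^t/U^{t+1}\to W_t$, and $\alpha$ lies in the kernel of the linear map
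\begin{equation}\label{E:section}
\{\alpha\;;\;\alpha(W^t)\subset U^{t+1}\text{ for all } t\}\to\n,\qquad\alpha\mapsto\alpha\beta .
\end{equation}
This map is surjective, because $\beta(U^t)=\im\beta\cap W^t$. Hence the stratum has the equivariant homology of $\prod_tGr(n_t,W_t)\times BGL_{n_0}$. This is even, and free over $R^\star$ on the classes $g_1\otimes\dots\otimes g_\ell\otimes g_0$.

The image of (\ref{E:basis}) is supported on the closed set where $\dim U^t\geqslant n_t+\dots+n_\ell+n_0$ for all $t$, in which our stratum is open. It is computed by the refined pullback for the section (\ref{E:section}), so it restricts on the stratum to $\pm g_1\otimes\dots\otimes g_\ell\otimes g_0$. By evenness, the long exact sequences of the stratification break into short ones. So these images form a basis.
\end{proof}

\paragraph{\textbf{4.6.}} We can now compare submodules with quotients. Assume that $v$ is supported on at least two vertices.

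\begin{lem}\label{L:3} For all $i,k\in I$, the image of $\HH(Z_i\cap Z_k^*)$ in $\A_v$ is contained in $\phi(\tA\A_i^+\cap\A_k^+\tA)$.
\end{lem}
\begin{proof} If $k\neq i$, the family $Z_k^*$ is right saturated with respect to $i$, because $\Hom(S_i,S_k)=0$. By Lemma~\ref{L:1}, the image of $\HH(Z_i\cap Z_k^*)$ in $\HH(Z_k^*)$ is $\HH(Z^*_k)\A_i^+$. Its image in $\A$ is therefore $\A_k^+\A\A_i^+=\phi(\A_k^+\tA\A_i^+)$.

Now let $k=i$. Fix $V'=\bigoplus_{j\neq i}V_j$, and put $G'=\prod_{j\neq i}GL(V_j)$. Set
$$\mathcal N_n=\{(\alpha,\beta)\;;\;\dim U=n,\ \alpha\beta=0\},\qquad\mathcal X=\{\xi\in\End(W)\;;\;\xi^2=0\}.$$
We map $\mathcal N_n$ to $\mathcal X$ by $\xi=\beta\alpha$. The part $\mu'$ of the moment map at the vertices $j\neq i$ depends only on $(\xi,x')$. So does nilpotency, since there is no loop at $i$. Let $\bar\Lambda$ be the closed set of pairs $(\xi,x')$ defined by these two conditions.

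Let $N$ be a variety with an equivariant map to $\mathcal X$, for the group $L\times G'\times T$, where $L$ is a general linear group acting trivially on $\mathcal X$. Put $\Lambda(N)=\bar\Lambda\times_{\mathcal X}N$, so that $\Lambda(\mathcal N_{v_i})=\Lambda_v$. For each word $\bj$ of dimension $v-v_i\delta_i$, choose a homogeneous basis of $V'$ with colours $j_1,\dots,j_\ell$. It identifies $W$ with the space of 4.5, and defines a Borel subgroup $B\subset G'$ with nilradical $\n'$. Let $\Y_\bj(N)\subset N$ be the locus where $\xi(W^t)\subset W^{t+1}$ for all $t$, and let $\Rep^+$ be the space of strictly triangular $x'$. Then $\mu'$ maps $\Y_\bj(N)\times\Rep^+$ to $\n'$, and its zero set lies in $\Lambda(N)$. Pullback to this product, the refined Gysin map along $\{0\}\subset\n'$ and induction from $B$ to $G'$ define
$$\Theta_\bj:\HH(\Y_\bj(N))\to\HH(\Lambda(N)).$$
These maps commute with proper pushforward and smooth pullback in $N$, and with Chern classes of equivariant bundles on $N$.

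For $N=\mathcal N_n$ we have $\Y_\bj(N)=\Y_{\bj,n}$. The self-intersection formula and the formula for integration over $G'/B$ give
$$\iota\,\Theta_\bj(\gamma)=\pm\,\mathrm{Sym}_w\Big(\iota^\star(\gamma)\prod_{s<t}\zeta_{j_sj_t}(w_s-w_t)\Big),$$
where $\iota^\star$ is the pushforward to the representation space of $Q^\star$ and the sign depends only on $\bj$. The factors in this product are precisely those by which the shuffle products of $Q$ and $Q^\star$ differ. Since $\iota$ is injective, we get
\begin{equation}\label{E:Theta}
\Theta_\bj\phi_\bj(b)=\pm\phi(\bar b),
\end{equation}
where $b\mapsto\bar b$ is the multiplication map $\B_\bj\to\tA$.

Call $N$ \emph{good} if the images of the $\Theta_\bj$ span $\HH(\Lambda(N))$. By (\ref{E:loc}), an invariant open subset of a good variety is good, and a variety stratified by good varieties is good. Each $\mathcal N_\rho$ is good, by (\ref{E:Theta}) and the surjectivity of $\phi$. Its open subset where $\alpha$ is surjective and $\beta$ is injective is a principal $GL_\rho$-bundle over the set $\mathcal X^\rho\subset\mathcal X$ of matrices of rank $\rho$. So $\mathcal X^\rho$ is good.

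Next let $N\subset\mathcal N_n$ be a stratum on which $\alpha$, $\beta$ and $\xi$ have fixed ranks, that of $\xi$ being $\rho$. To a point of $N$ attach $\xi$ and the flag
$$\im\xi\subset\im\beta\subset\ker\alpha\subset\ker\xi .$$
This maps $N$ onto a partial flag bundle over $\mathcal X^\rho$. A fibre is the set of factorizations of $\xi:W/\ker\alpha\to\im\beta$ as an injection into $U$ followed by a surjection. It is a single $GL(U)$-orbit. The stabilizer is an extension of $GL(\mathcal K)$ by a unipotent group, where $\mathcal K=\ker\beta/(\ker\beta\cap\im\alpha)$. So $N/GL(U)\to\mathcal X^\rho$ is a smooth fibration, and the cohomology of its fibres is generated by the Chern classes of $\mathcal K$ and of the subquotients of the flag. By the Leray--Hirsch theorem, $\HH(\Lambda(N))$ is spanned by polynomials in these classes applied to pullbacks from $\HH(\Lambda(\mathcal X^\rho))$. Hence $N$ is good.

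It follows that $N=\{\ker\beta\neq0,\ \coker\alpha\neq0\}\subset\mathcal N_{v_i}$ is good. For this $N$ we have $\Lambda(N)=Z_i\cap Z_i^*$. So a class on $Z_i\cap Z_i^*$ is a sum of classes $\Theta_\bj(\gamma)$ with $\gamma\in\HH(\Y_\bj(N))$. By Lemma~\ref{L:1} and its left-hand version, the image of $\gamma$ in $\HH(\Y_\bj)$ lies in both $\HH(\Y_\bj)\A_i^+$ and $\A_i^+\HH(\Y_\bj)$. By Lemma~\ref{L:2}, it equals $\phi_\bj(b)$ for some $b\in\B_\bj\A_i^+\cap\A_i^+\B_\bj$. We conclude by (\ref{E:Theta}).
\end{proof}

\paragraph{\textbf{4.7.}} We prove that $\phi$ is injective in dimension $v$, assuming that it is bijective in all smaller dimensions. By 4.2 we may suppose that $v$ is supported on at least two vertices.

Fix $i$ and put $\tA^r=\sum_{s\geqslant r}\tA\A_{s\delta_i}$, and define $\A^r$ likewise. For $r\geqslant1$ consider
$$(\tA/\tA^1)_{v-r\delta_i}\otimes_R\A_{r\delta_i}\longrightarrow(\tA^r/\tA^{r+1})_v\stackrel{\phi}{\longrightarrow}(\A^r/\A^{r+1})_v .$$
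The first map is surjective. The composite is bijective, by the induction hypothesis and Lemma~\ref{L:1}. So the second map is bijective, and $\phi$ maps $(\tA\A_i^+)_v$ isomorphically onto $(\A\A_i^+)_v$. Composing the pushforward from $Z_i$ with the inverse of this isomorphism gives a map
$$\psi_i:\HH(Z_i)\to\tA_v .$$
In the same way $\phi$ is injective on $(\A_k^+\tA)_v$, and we get $\psi_k^*:\HH(Z_k^*)\to\tA_v$.

By Lemma~\ref{L:3}, the maps $\psi_i$ and $\psi_k^*$ agree on $\HH(Z_i\cap Z_k^*)$ for all $i,k$. Hence $\psi_i$ and $\psi_j$ agree on $\HH(Z_i\cap Z_j\cap Z_k^*)$ for every $k$. Since the $Z_k^*$ cover $\Lambda_v$, they agree on $\HH(Z_i\cap Z_j)$. By (\ref{E:MV}), the $\psi_i$ glue to a map $\psi:\A_v\to\tA_v$. By construction $\psi\phi$ is the identity on each $(\tA\A_i^+)_v$, and these submodules span $\tA_v$. So $\phi$ is injective, and the proof of Theorem~\ref{T:1} is complete. \qed

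\section{Proof of Theorem~\ref{T:2}}

\paragraph{\textbf{5.1.}} Let $Q$ be arbitrary, and extend scalars to $R_0$ throughout. Put $\J=\ker\pi$. Let $\F^+$ be the augmentation ideal of $\F$, and set
$$\J^<=\F^+\J+\J\F^+,\qquad\M=\J/\J^< .$$
A set of homogeneous elements generates the ideal $\J$ if and only if it spans $\M$. The ring $\Sh_v$ of colour-symmetric polynomials acts on $\F_v$ by multiplication inside the brackets $\langle\ \rangle$, and $\J_v$, $\J^<_v$ are submodules. For a quiver without loops and a large torus, Section 4 and the injectivity of $\iota$ show:
\begin{equation}\label{E:M}
\begin{gathered}
\M_v=0\text{ unless }v=n\delta_i+\delta_j\text{ with }1\leqslant n\leqslant m_{ij}+1,\\
\text{and then }\M_v\text{ is generated by }S^n_{ij}(1)\text{ over }\Sh_v .
\end{gathered}
\end{equation}
Here we use (\ref{E:Sii}), and the equality $S^1_{ji}(1)=-S^1_{ij}(1)$ for $i\neq j$.

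\vspace{.1in}

\paragraph{\textbf{5.2.}} Fix $v$ and a prime ideal $\p$ of $R_0[z_{i,a}]$, with local ring $\OO$. A subscript $\p$ denotes extension of scalars from $\Sh_v$ to $\OO$. These functors are exact and, as $\p$ varies, jointly faithful. It is therefore enough to prove our statements after applying each of them.

Call two variables $z,z'$ of the same colour \emph{equivalent} if $z-z'\in\p+\Z\hbar$. Let $\hat I$ be the set of classes, and let $\hat v\in\N^{\hat I}$ record their sizes. We define two quivers on $\hat I$.
\begin{itemize}
\item $\hat Q$ has an arrow $\hi\to\hj$ of weight $u_e$ for each arrow $e:i\to j$ of $E$ and each pair of \emph{distinct} classes $\hi,\hj$ of colours $i,j$.
\item $Q^\circ\subset\hat Q$ consists of those arrows for which $z'-z+u_e\in\p+\Z\hbar$, where $z\in\hi$ and $z'\in\hj$.
\end{itemize}
Neither quiver has loops, and $T$ is large for both. By the definition of $R_0$, the last condition never holds for a loop $e$ and equivalent $z,z'$. Let $Q'$ be either of the two quivers, and mark the objects attached to it with a prime. For distinct variables $z\in\hi$ and $z'\in\hj$, the ratio $\zeta_{ij}(z-z')/\zeta'_{\hi\hj}(z-z')$ is then a product of linear forms outside $\p$ and of their inverses.

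\begin{lem}\label{L:4} There is an $\OO$-linear isomorphism $\eta:(\F_v)_\p\to(\F'_{\hat v})_\p$ with $\pi'\eta=\pi$. It induces an isomorphism $(\M_v)_\p\simeq(\M'_{\hat v})_\p$.
\end{lem}
\begin{proof} Let $\Sigma$ be the set of total orderings of the variables $z_{i,a}$. To evaluate an element of $\F_v$ at $\sigma\in\Sigma$, take its component on the colour word of $\sigma$, and substitute the $s$th variable of $\sigma$ for $t_s$. This maps the free $\OO$-module $(\F_v)_\p$ to the algebra of functions $\Sigma\to\OO$. The map is bijective over the fraction field, hence injective. Its image is the subalgebra generated by the $t_s$ and by the indicator functions of the colour at each position. The same holds for $Q'$, with classes in place of colours.

The two images coincide. Indeed, inequivalent variables of the same colour differ by a unit. So for each class $\hj$ some polynomial $f_{\hj}\in\OO[t]$ equals $1$ on $\hj$ and $0$ on the other variables of that colour. Call the common image $\mathcal F$.

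Let $\zeta_\sigma$ be the product of the factors $\zeta(z-z')$ over all pairs with $z$ before $z'$ in $\sigma$. Then $\pi(g)=\sum_\sigma g(\sigma)\zeta_\sigma$, and similarly for $\pi'$. An element of $\mathcal F$ whose values are units is invertible in $\mathcal F$, since it is a root of a monic polynomial with invertible constant term. It follows that the function $\sigma\mapsto\zeta_\sigma/\zeta'_\sigma$ is a unit of $\mathcal F$. Let $\eta$ be multiplication by it. Then $\pi'\eta=\pi$, so $\eta$ identifies the two kernels.

Finally, $\J^<_v$ is the sum, over the proper intervals $b$ of positions, of the kernels of the maps $1\otimes\pi\otimes1$ with $\pi$ applied in the positions $b$. By flatness, such a kernel becomes over $\OO$ the set of $g\in\mathcal F$ with $\sum g(\sigma)\zeta_\sigma=0$ on each class of orderings which agree outside $b$. The same description holds for $Q'$, so $\eta$ identifies these submodules too.
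\end{proof}

\paragraph{\textbf{5.3.}} We show that the elements $S^n_{ij}(f)$ with $n\leqslant m_{ij}+1$ span $\M$. Take $Q'=\hat Q$. By Lemma~\ref{L:4} and (\ref{E:M}), we may assume that $\hat v=n\delta_{\hi}+\delta_{\hj}$ with $n\leqslant m'_{\hi\hj}+1\leqslant m_{ij}+1$. We must reach the generator $S'=S'^{\,n}_{\hi\hj}(1)$.

If $\hi=\hj$, then $n=1$, and (\ref{E:Sii}) gives $\eta S^1_{ii}(1)=p_{ii}(z_1-z_2)p_{ii}(z_2-z_1)S'$. If $\hi\neq\hj$, then $p'_{\hi\hj}=p_{ij}$. Take $f=1$ when $i\neq j$, and $f=f_{\hj}(w)$ when $i=j$. Comparing (\ref{E:Delta}) for $Q$ and for $\hat Q$ gives $\eta S^n_{ij}(f)=\Delta S'$, where $z_1,\dots,z_n$ are the variables in $\hi$ and $w$ is the variable in $\hj$. In both cases the factor in front of $S'$ is a unit of $\OO$. Thus $\pi$ identifies $\tA\otimes R_0$ with the subalgebra $\pi(\F)$ of $\Sh$.

Over $R_1$, any two vertices of $Q^\circ$ are joined by at most one edge. Lemma~\ref{L:4} and (\ref{E:M}) then give $\M_v\otimes R_1=0$ whenever $\sum_iv_i>3$. This proves (b).

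\vspace{.1in}

\paragraph{\textbf{5.4.}} To finish the proof of (a), we show that $\iota$ is injective with image $\pi(\F)$. This suffices, since $\iota(D_{i,k})$ is $z_{i,1}^k$ times a unit depending only on $i$.

Let $T_v\subset G_v$ be the diagonal torus, so that $(\A_v)_\p$ is the localization of $H_*^{T_v\times T}(\Lambda_v)$ at $\p$. The representation space $\Rep^\circ$ of $Q^\circ$ is a subspace of $\Rep_v$, and no weight of $\Rep_v/\Rep^\circ$ lies in $\p$. For each $e\in\bar E$, at most one arrow labelled $e$ leaves a given class, and the arrow labelled $e^*$ leads back to that class. So the two moment maps agree on $\Rep^\circ$, and $\Lambda_v\cap\Rep^\circ=\Lambda^\circ_{\hat v}$.

By the localization theorem, pushforward is an isomorphism $(\A^\circ_{\hat v})_\p\to(\A_v)_\p$. Under it, $\iota$ and $\iota^\circ$ differ by the Euler class of $\Rep_v/\Rep^\circ$, which is a unit. The map $\iota^\circ$ is injective, and its image is that of $\pi^\circ$ by Theorem~\ref{T:1}. By Lemma~\ref{L:4}, the maps $\pi^\circ$ and $\pi$ have the same image in $\OO$. This proves Theorem~\ref{T:2}. \qed

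\vspace{.1in}

\paragraph{\textbf{5.5.}} We end with the one-loop quiver over $K$. In \cite{AS} the operators $\ad(D_{0,l})$ act as multiplication by power sums. So \cite[Thm.~3.1]{AS} says that $\J$ is generated by the symmetric multiples of $\langle h(t_2-t_1)\rangle$ and of
$$y=\langle t_1-2t_2+t_3\rangle=[\tD_0,[\tD_0,\tD_1]].$$
The former are the relations (\ref{E:Sii}). Granting the identity $\pi(y)=0$, it remains by Theorem~\ref{T:2} to see that $y$ generates $\M_3$.

Suppose that $(\M_3)_\p\neq0$. Then $Q^\circ$ has two vertices $i,j$ joined by one edge, $\hat v=2\delta_i+\delta_j$, and $(\M_3)_\p$ is generated by the Serre element $S=\pm(\langle1\rangle_{iij}-2\langle1\rangle_{iji}+\langle1\rangle_{jii})$. Let $e$ be the arrow $i\to j$ of the double, and put $s_a=z_a-w-u_e$. The quadratic relations of $Q^\circ$ read $\langle s\rangle_{ij}=\langle s+\hbar\rangle_{ji}$ and $\langle s_2-s_1-\hbar\rangle_{ii}=0$, together with their colour-symmetric multiples. Using them to move all terms to the word $iji$, one finds that $(s_1+s_2+\hbar)S$ and $s_1s_2S$ vanish in $\M$. Hence $\{s_1,s_2\}=\{0,-\hbar\}$ modulo $\p$.

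There is therefore an ordering $\sigma$ with $t_2-t_1\equiv\hbar$ and $t_3-t_2\equiv-u_e$ modulo $\p$. Both values are roots of $h$, so evaluation at $\sigma$ modulo $\p$ kills $\J^<_3$. It sends $y$ to the unit $-u_e-\hbar$. By Nakayama's lemma, $y$ generates the cyclic module $(\M_3)_\p$.

\end{document}
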